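\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\DP}{\mathrm{DP}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}

\title{No Small Linear, Semidefinite or Dynamic Program Approximates\\
Maximum Weight Independent Set of Segments\\ within a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

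\begin{abstract}
In the Maximum Weight Independent Set of Polygons (MWISP) problem we have to select pairwise disjoint polygons of largest total weight from a given collection. The problem has a quasi-polynomial time approximation scheme, which is a dynamic program over a family of regions [Adamaszek and Wiese, SODA 2014]. In polynomial time the best known ratio is $n^{\eps}$, even for line segments. It has been open whether a smaller table, or a convex relaxation, can give a PTAS or at least a constant factor. We prove unconditionally that this is impossible. There are sets of $n$ segments, or of $n$ triangles, for which every linear program, semidefinite program or pure dynamic program that achieves ratio $\rho$ for all weights has size
\[
n^{\Omega\left(\frac{\log\log n}{\log\log\log n}\cdot\frac{1}{\ln\rho}\right)}.
\]
In particular, polynomial size permits no ratio better than $(\log n)^{\Omega(1/\log\log\log n)}$.

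The usual planar encodings of constraint satisfaction problems cannot give such a bound, since their gap is inversely proportional to their difficulty. We improve on this trade-off by an unbounded factor. Our instance is a grid that is folded repeatedly into itself. Every level of the folding forces a separate loss, while all levels are controlled by the same choices of segments.
\end{abstract}

\section{Introduction}

The \textsc{Maximum Independent Set} problem asks for a heaviest set of pairwise non-adjacent vertices in a graph. For general graphs there is little hope for a useful guarantee, as even a ratio of $n^{1-\eps}$ is $\mathsf{NP}$-hard to achieve~\cite{Zuc}. Much attention has therefore gone to graphs that come from geometry. In the Maximum Weight Independent Set of Polygons (MWISP) problem the vertices are polygons in the plane, and two of them are adjacent if they overlap. The problem is $\mathsf{NP}$-hard already for line segments~\cite{KN}.

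Two kinds of algorithms are known for it. In polynomial time one can achieve a ratio of $n^{\eps}$~\cite{FP,CPW}. In quasi-polynomial time one can achieve $1+\eps$. The latter was shown by Adamaszek and Wiese~\cite{AW14} for polygons with polylogarithmically many vertices. Their algorithm GEO-DP is a dynamic program with one table entry for each region with at most $k$ edges, where $k$ is polylogarithmic. They suggested that the same program with constant $k$ might lead to better polynomial time algorithms. For unweighted axis-parallel rectangles, dynamic programs of this type have since given constant factors~\cite{Mit,GKMMPW}. For segments with arbitrary directions the ratio has stayed at $n^{\eps}$, and no lower bound has ruled out that some table of polynomial size yields a PTAS.

In this paper we show that no such table exists, not even for a constant factor. The same holds for all linear and semidefinite relaxations of polynomial size.

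\subsection{Our Contribution}

We consider programs that may depend on the geometric objects in an arbitrary way, and that then have to handle every assignment of weights. This is the standard model of extended formulations~\cite{Yan,BFPS,LRS} and of pure dynamic programming~\cite{JS,Kor}. It includes GEO-DP for every choice of its parameter, and all levels of the Sherali--Adams and Lasserre hierarchies. Let
\[
\lambda(n):=\frac{\log\log n}{\log\log\log n}.
\]
We construct sets of $n$ segments for which a program with ratio $\rho$ must have size $n^{\Omega(\lambda(n)/\ln\rho)}$ (Theorem~\ref{thm:main}). The bound holds for triangles as well. Hence a ratio of $1+\eps$ requires size $n^{\Omega(\lambda(n)/\eps)}$, and polynomial size does not suffice for any constant ratio. Together with~\cite{AW14}, this shows that the smallest $(1+\eps)$-approximate programs for triangles have quasi-polynomial but not polynomial size. To the best of our knowledge, this is the first result that excludes a constant ratio for MWISP in a general model of algorithms.

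Our result needs no complexity assumption, but it is not a hardness result for all algorithms. It does not cover algorithms that choose their subproblems or constraints after inspecting the weights. Whether such an algorithm can be a PTAS remains open.

The main obstacle in the proof is planarity. Suppose that we encode a constraint satisfaction problem in a planar pattern of objects with $N$ possible positions each, so that a program needs size $N^{\Omega(K)}$ to refute it. In the usual grid-like patterns, dropping an $O(1/K)$ fraction of the objects makes the instance easy, as in Baker's technique~\cite{Bak}. So the gap is only $1+O(1/K)$. A $t$-fold graph product raises the gap to $e^{\Theta(t/K)}$, but it also raises the number of objects to $N^{\Theta(t)}$. For a constant gap we need $t=\Theta(K)$, and then the bound $N^{\Omega(K)}$ is merely polynomial. What we need is an instance of the same difficulty in which every solution loses a fraction $\omega(1/K)$.

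We obtain such an instance with two ideas. First, we take a grid of width $K$ and fill it with folded copies of smaller grids of the same width, recursively for $L\approx\log K/\log\log K$ levels. Each of these grids checks its own unsatisfiable system of equations, so every solution must cut all of them. We show that the cuts for one level are concentrated on a small part of the next level. Thus the losses add up to $\Omega(L/K)$. Secondly, we avoid paying for the $L$ levels in the number of objects. The position of an object is only an index into a table, and one table entry holds the values for all levels at once. The tables are encoded in the weights, so a program cannot read the values for one level without handling the whole index.

\subsection{Related Work}

The QPTAS of~\cite{AW14} extends an earlier one for rectangles~\cite{AW13}. It was generalized to arbitrary polygons by Har-Peled (see~\cite{AHW}), and to connected subgraphs of planar graphs by Pilipczuk, van Leeuwen, and Wiese~\cite{PLW}. Recently, Bonnet and Chang~\cite{BC} gave a QPTAS for all classes with strongly edge-sublinear separators, which needs no geometric representation. For unweighted rectangles, Chuzhoy and Ene~\cite{CE} gave a faster scheme, and the best known polynomial time ratio is $2+\eps$ (see~\cite{GRR}). For weighted rectangles the natural LP yields an $O(\log\log n)$-approximation~\cite{CW}.

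Known lower bounds for geometric independent set in the plane concern the dependence of approximation schemes on $\eps$~\cite{Marx,CKO}, or one particular kind of cut. For the latter, Pach and Tardos~\cite{PT} constructed disjoint segments of which guillotine cuts can separate only a polynomially small fraction.

The results closest to ours are for graphs without a geometric representation. Bazzi, Fiorini, Pokutta, and Svensson~\cite{BFPS2} showed that for general graphs no LP or SDP of polynomial size approximates independent set within a constant factor. Jukna and Seiwert~\cite{JS} proved the first superpolynomial bounds for approximating pure dynamic programs. Korhonen~\cite{Kor} bounded the size of exact ones for independent set in terms of the treewidth.

We use several known tools. The systems of equations are those of Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}. Lemma~\ref{lem:lifting} is a version for large alphabets of a theorem of Lee, Raghavendra, and Steurer~\cite{LRS}, which builds on~\cite{CLRS}, and its proof follows theirs. Letting rows and columns meet in a grid, and obtaining equalities from cycles of inequalities, are ideas from the reductions of Marx~\cite{Marx}. Replacing segments by thin copies of a configuration goes back to~\cite{PT}, and amplifying a gap by graph products to~\cite{GJ}.

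\subsection{Problem Definition and Notation}

We are given a set $\cP$ of segments or polygons and weights $w\in\R^{\cP}_{\ge0}$. A subset of $\cP$ is \emph{independent} if its members are pairwise disjoint, and $\OPT(w)$ denotes the maximum weight of an independent set. We write $[N]:=\{1,\dots,N\}$, and $\log$ is to base $2$. Expectations are with respect to the uniform distribution.

Segments are closed. Two segments \emph{cross} if they are not parallel and meet in a point interior to both. Our proofs use only that certain pairs of segments cross and that certain pairs are disjoint. Both properties survive small perturbations, so the coordinates can be taken rational. If we replace each segment by a sufficiently thin open triangle that has the segment as a side, then crossing segments become overlapping triangles and disjoint segments become disjoint triangles. Hence all our results hold for triangles too, and from now on we speak only of segments.

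\section{Relaxations and Dynamic Programs}

\begin{defn}
A \emph{relaxation of size $r$} for $\cP$ is a set $\cX\subseteq\R^{\cP}$ that contains the characteristic vector of every independent set and has the form
\[
\cX=\{\pi(X): X\in\mathcal A,\ X\succeq0\}.
\]
Here $\mathcal A$ is an affine space of symmetric $r\times r$ matrices and $\pi$ is an affine map. The relaxation has \emph{ratio $\rho$} if $w\cdot x\le\rho\cdot\OPT(w)$ for all $x\in\cX$ and all $w\ge0$.
\end{defn}

A linear program with $r$ nonnegative variables and any number of equations is the special case in which all matrices are diagonal.

\begin{defn}
A \emph{dynamic program of size $r$} for $\cP$ is a sequence of $r$ gates. Each gate is the constant $0$, the weight $w(P)$ of some $P\in\cP$, or the sum or the maximum of two earlier gates. Let $\DP(w)$ be the value of the last gate. The program has \emph{ratio $\rho$} if $\OPT(w)/\rho\le\DP(w)\le\OPT(w)$ for all $w\ge0$.
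\end{defn}

For $n$ triangles, GEO-DP with parameter $k$ is such a program of size $n^{O(k^2)}$~\cite{AW14}. The next two lemmas are standard (see~\cite{MRC} and~\cite{Yan,GPT,BFPS}), and we prove them in Appendix~\ref{apx:other}.

\begin{lem}\label{lem:dp}
If $\cP$ has a dynamic program of size $r$ and ratio $\rho$, then it has a relaxation of size at most $4r$ and ratio $\rho$.
\end{lem}

\begin{lem}\label{lem:factor}
Suppose that $\cP$ has a relaxation of size $r$ and ratio $\rho$, and let $C>0$. Then there are positive semidefinite matrices $X_I$ and $Y_w$ of order $r+1$ such that $C-w(I)=\Tr(X_IY_w)$ for every independent set $I$ and every $w\ge0$ with $\rho\cdot\OPT(w)\le C$.
\end{lem}

\subsection{A Criterion for Large Size}

Let $\Sigma_1,\dots,\Sigma_m$ be finite sets. A real function on $\Sigma_1\times\dots\times\Sigma_m$ has \emph{degree at most $d$} if it is a sum of functions that depend on at most $d$ coordinates each. A function $D$ is \emph{$d$-positive} if $\E[Dg^2]\ge0$ for all $g$ of degree at most $d$. A \emph{family of tables} $T$ consists of maps $T_e:[N]\to\Sigma_e$ for $e\in[m]$. For $a\in[N]^m$ we write $T(a):=(T_1(a_1),\dots,T_m(a_m))$.

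\begin{lem}\label{lem:lifting}
Let $F:\Sigma_1\times\dots\times\Sigma_m\to[0,1]$. Let $D$ be $d$-positive with $|D|\le\Delta$ and $\E[DF]\le-\eps<0$, and let $N\ge(8m\Delta/\eps)^{16}$. Suppose that there are positive semidefinite matrices $X_a$ and $Y_T$ of order $r$ with $F(T(a))=\Tr(X_aY_T)$ for all $a\in[N]^m$ and all families of tables $T$. Then $r\ge N^{d/4}$.
\end{lem}

The proof is in Appendix~\ref{apx:lifting}. What matters for us is that the bound is $N^{\Omega(d)}$ although a single table entry may consist of many bits. In our application the vector $a$ will describe an independent set and $T$ will describe the weights.

\section{Constructing the Hard Instance}

The construction has three steps. First, we show that any system of disjoint closed curves in the plane can be turned into segments that pass labels along the curves. Then we define the folded grid and prove that its levels force separate losses. Finally, we place curves and equations on the folded grid, which defines the weights.

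\subsection{Reduction to Layouts}

Consider a line, called the \emph{spine}, and finitely many disjoint simple closed curves, called \emph{loops}. Each loop crosses the spine transversally in a finite, positive number of points, its \emph{feet}. The feet divide the loops into upper and lower \emph{arcs}. We split each arc at an interior point, its \emph{apex}, into two \emph{edges}. So each loop is a cycle of edges whose vertices are alternately feet and apices.

\begin{defn}
A \emph{layout} consists of a spine, loops, and disjoint intervals of the spine, called \emph{cells}, such that:
\begin{itemize}
\item[(L1)] at least one foot of every arc lies outside all cells;
\item[(L2)] every cell has a \emph{keeper}, which is a loop with exactly two feet that are consecutive on the spine, the right one being the leftmost foot in the cell.
\end{itemize}
An edge is \emph{attached} to a cell if its foot lies in that cell.
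\end{defn}

Fix a layout and an integer $N$. An \emph{object} is an edge together with a \emph{loop label} in $[N]$ and, if the edge is attached to a cell, a \emph{cell label} in $[N]$. For the attached edges of a keeper the two labels must be equal. A \emph{labeling} $a$ assigns an element of $[N]$ to each loop. It determines a set $I(a)$ with one object per edge, where the cell label is the label of the keeper.

Orient all loops. Orient each keeper so that, at its foot in the cell, the lower edge precedes the upper edge. Two distinct objects \emph{conflict} in the following cases.
\begin{itemize}
\item[(C1)] They have the same edge.
\item[(C2)] Their edges are consecutive on a loop, and the earlier one has the larger loop label. If the common vertex lies in a cell, we also require that the cell labels are equal.
\item[(C3)] Their edges are attached to the same cell. One is the upper edge of the keeper and has the smaller cell label, or one is the lower edge of the keeper and has the larger cell label.
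\end{itemize}
Given a set of objects without conflicts, call a loop \emph{complete} if the set has an object for each of its edges. Call it \emph{intact} if in addition the keepers of all cells it meets are complete.

\begin{prop}\label{prop:labels}
In a set of objects without conflicts, all objects of an intact loop have the same loop label. If a keeper is complete, its label is the cell label of every object attached to its cell.
\end{prop}

\begin{proof}
Along a complete keeper the labels do not decrease, by (C3) at its foot in the cell and by (C2) at its other three vertices. So they are equal, and (C3) bounds every cell label in this cell from both sides. For an intact loop, (C2) now applies at every vertex.
\end{proof}

\begin{lem}\label{lem:segments}
For every $\eta>0$ we can assign to each object a segment whose endpoints are within distance $\eta$ of $(0,0)$ and $(1,0)$, respectively, such that conflicting objects get crossing segments and, for every labeling $a$, the segments of $I(a)$ are pairwise disjoint.
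\end{lem}

\begin{proof}
\emph{The nominal drawing.} Take the $x$-axis as the spine and contract every cell to a point. Draw an arc with feet $x<x'$ as two segments that meet in the apex $((x+x')/2,\pm(x'-x)^2)$, with the sign given by its side. By (L1), no two arcs on the same side have the same pair of feet. An arc nested in another one is drawn strictly closer to the axis, so edges meet only in common endpoints. Around a contracted cell, the edges on either side appear in the original order of their feet.

Now apply to the half-plane $\pm y\ge0$ the projective map
\[
(x,y)\ \mapsto\ \frac{\zeta\cdot(\xi x,0)+|y|\cdot(1,\pm\xi)}{\zeta+|y|}.
\]
The two maps agree on the axis. They send segments to segments, keep the two sides, and preserve the order of the edges around each vertex. For small $\xi>0$ and much smaller $\zeta>0$, all feet are within $\eta/2$ of $(0,0)$ and all apices are within $\eta/2$ of $(1,0)$. Upper edges have positive slope and lower edges have negative slope. Among the edges attached to a cell on one side, an edge whose foot was further left is steeper. So among all edges attached to a cell, those of the keeper have the largest and the smallest slope. We call this drawing \emph{nominal}.

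\emph{The segments.} Choose $\delta_1\gg\delta_2\gg\dots\gg\delta_6>0$, each sufficiently small in terms of the nominal drawing, $N$, $\eta$ and the previous ones. At each vertex of a loop, call one of its two edges the \emph{bar} and the other the \emph{stem}. At an apex we take as the bar an edge that is not attached to a cell, which is possible by (L1). The \emph{pivot} of an edge is its midpoint, with one exception made below.

The line of an object is defined as follows. If its edge is not attached, start with the nominal line. Otherwise let $c$ be the contracted cell and $a'$ the cell label, and let $k\ge0$ be the number of feet in the cell to the left of the foot of the edge. Start with the line through the pivot and the \emph{anchor} $c+(k\delta_3,a'\delta_2)$. In both cases, rotate the line about the pivot by the angle $\pm a\delta_5$, where $a$ is the loop label. The sign depends only on the edge and is chosen below.

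It remains to say where the segment ends. At a vertex where the edge is the bar, it ends $\delta_4$ beyond the anchor if the vertex lies in a cell, and $\delta_1$ beyond the nominal vertex otherwise. At a vertex where the edge is the stem, consider the line that the bar has for the same loop label, and for the same cell label if the vertex lies in a cell. The segment ends $\delta_6$ before it reaches that line.

\emph{Conflicts.} For (C2), consider a stem and a bar at a common vertex, with equal cell labels if the vertex lies in a cell. Their lines meet in the interior of the bar's segment. As the loop label of the bar grows, the meeting point moves strictly monotonically along the line of the stem. Hence the segments cross either whenever the bar has the smaller loop label, or whenever it has the larger one. Which case occurs depends only on the vertex, the sign of the bar, and the side of the bar's pivot on which the vertex lies. Changing either of the last two exchanges the cases. So we can choose the sign of the bar to obtain (C2).

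An edge that is the bar at both of its ends is not attached. We choose its sign for the first end. If this sign is wrong for the second end, we move the pivot to the point $\delta_1/2$ beyond the second end. This changes the side for the second end only.

For (C1), distinct objects of one edge have different slopes and contain the pivot in their interiors. For (C3), suppose that the upper edge of the keeper has a smaller cell label than another edge attached to the cell. If $\delta_3=\dots=\delta_6=0$, its segment starts vertically below the other one. It has the larger nominal slope, so it is above the other one at $x=1/2$. Thus they cross, and they still do for small $\delta_3,\dots,\delta_6$. The lower edge is symmetric.

\emph{Disjointness.} Fix a labeling. All segments are within $O(\delta_1)$ of their nominal edges, so only edges with a common nominal endpoint can meet. A stem ends before the line of its bar. It remains to consider two edges attached to the same cell by different feet. If $\delta_4=\delta_5=\delta_6=0$, their segments start at different points of one horizontal line. They leave it on different sides, or on the same side with the left one steeper. So they are disjoint, and they stay disjoint for small $\delta_4,\delta_5,\delta_6$.
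\end{proof}

Since all these segments are almost identical, we can iterate the construction.

\begin{lem}\label{lem:product}
For every $t\ge1$ we can assign a segment to each $t$-tuple of objects such that:
\begin{itemize}
\item two tuples get crossing segments if their entries conflict in the first position in which they differ;
\item for all labelings $a^1,\dots,a^t$, the segments of $I(a^1)\times\dots\times I(a^t)$ are pairwise disjoint.
\end{itemize}
\end{lem}

\begin{proof}
For $t=1$ this is Lemma~\ref{lem:segments}. Given the segments for $t-1$, replace each by a copy of the family from Lemma~\ref{lem:segments}, under a similarity that maps $(0,0)$ and $(1,0)$ to its endpoints. The object in the copy is the last entry of the tuple. For small $\eta$, the copies of two crossing segments cross pairwise, and the copies of two disjoint segments are disjoint.
\end{proof}

\subsection{Folding the Grid}

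Let $L$ be a large integer, and set
\[
p:=6L,\qquad q:=p^2,\qquad H_j:=q^{2(L-j)}\quad(0\le j\le L),\qquad H:=H_0 .
\]

\subsubsection{Ribbons and Dominoes}

A \emph{ribbon of level $j$} is an array of \emph{blocks} with $H_j$ rows and $q$ columns. There is one ribbon of level $0$. All other ribbons consist of some of its blocks and are defined recursively.

Let $R$ be a ribbon of level $j<L$. Divide its rows into $q$ \emph{bands} of equal height. Divide each band into $p$ \emph{slabs}, numbered $o=0,\dots,p-1$, of $pH_{j+1}$ rows each. Slab $o$ contains $p-1$ \emph{boxes}. For $i=0,\dots,p-2$, box $i$ consists of the $p$ columns $o+ip+1,\dots,o+ip+p$ of the slab.

Into each box we fold one ribbon of level $j+1$, a \emph{child} of $R$, as a serpentine with $p$ \emph{layers}. For $f=0,\dots,p-1$, layer $f$ consists of the columns $fp+1,\dots,fp+p$ of the child. The layers fill the box from top to bottom. Even layers are placed upright and odd layers are rotated by $180^\circ$. Note that vertically adjacent blocks of a child are vertically adjacent in its parent.

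A ribbon of level $L$ is a single row. A \emph{domino} is a pair of consecutive blocks in such a ribbon. It \emph{belongs} to that ribbon and to all its ancestors. A domino of a ribbon $R$ \emph{spans hop $i$} of $R$ if its blocks lie in one row of $R$, in columns $i$ and $i+1$. Hop $i$ is \emph{inner} if $p\le i<q-p$.

\begin{lem}\label{lem:dominoes}
The number of dominoes is between $qH/2$ and $qH$. In a ribbon of level $j$, every inner hop is spanned by at least $H_j/2$ dominoes.
\end{lem}

\begin{proof}
Each ribbon of level $j<L$ has $qp(p-1)=q^2(1-1/p)$ children. So the number of dominoes is $(q-1)(1-1/p)^LH$, which lies in the stated range.

For the second claim we show by downward induction that at least $(1-3/p)^{L-j}H_j$ dominoes span each inner hop. This is clear for $j=L$. Let $i$ be an inner hop of a ribbon of level $j<L$. In every slab $o$ with $o\not\equiv i\pmod p$, columns $i$ and $i+1$ lie in a common box. In each of the layers $1,\dots,p-2$ of this box they form an inner hop of the child, and a domino that spans this hop of the child spans hop $i$ of the parent. Altogether these are $q(p-1)(p-2)\ge(1-3/p)H_j/H_{j+1}$ different inner hops of children. This completes the induction, and $(1-3/p)^L\ge1/2$.
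\end{proof}

\subsubsection{Cutting All Levels}

Let $Z$ be a set of dominoes. A band of a ribbon is \emph{cut} by $Z$ if, for some inner hop, all dominoes in the band that span this hop are in $Z$. Cutting all bands of one level takes only an $O(1/q)$ fraction of the dominoes. The next lemma shows that this price must be paid again on every level.

\begin{lem}\label{lem:cut}
Let $\beta_j$ be the fraction of the bands of level-$j$ ribbons that are cut by $Z$. Then $Z$ contains at least a fraction $\frac{1}{4q}\sum_{j<L}\beta_j$ of all dominoes.
\end{lem}

\begin{proof}
Call a ribbon of level at least $1$ \emph{heavy} if at least a $1/(3p)$ fraction of its dominoes is in $Z$. Consider a band of a level-$j$ ribbon that is cut at some hop. As in the previous proof, the band has $p-1$ children in each of which this hop gives $p-2$ inner hops. By Lemma~\ref{lem:dominoes}, each of these children has at least $(p-2)H_{j+1}/2\ge qH_{j+1}/(3p)$ dominoes in $Z$. A child has at most $qH_{j+1}$ dominoes, so these children are heavy. They are a $1/p$ fraction of the $p(p-1)$ children in the band.

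Pick a domino uniformly at random. All ribbons of one level have equally many dominoes, and so do all their bands. Let $h_j$ be the probability that the domino belongs to a heavy ribbon of level at most $j$, so $h_0=0$. With probability at least $\beta_j-h_j$ this does not happen and its band on level $j$ is cut. Given such a band, its ribbon of level $j+1$ is heavy with probability at least $1/p$. Therefore
\[
h_{j+1}-h_j\ \ge\ \frac{\beta_j-h_j}{p}\ \ge\ \frac{\beta_j-h_L}{p}.
\]
Summing over $j<L$ and using $L/p=1/6$ gives $h_L\ge\frac{6}{7p}\sum_{j<L}\beta_j$. The heavy ribbons without a heavy ancestor have disjoint sets of dominoes, and together they contain a fraction $h_L$ of all dominoes. Hence $Z$ contains at least a fraction $h_L/(3p)\ge\frac{1}{4q}\sum_{j<L}\beta_j$.
\end{proof}

\subsection{Defining the Weights}

Set $M:=H^2$ and $K:=qM=q^{4L+1}$. We split each block into a row of $M$ \emph{tiles}, so that every ribbon has $K$ columns of tiles.

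\subsubsection{The Layout}

Draw the ribbon of level $0$ in the plane, with each tile as a vertical interval and each column of tiles on one vertical line. The tiles are the cells. The spine runs along these $K$ lines alternately upwards and downwards, and turns above and below the array.

We draw each ribbon as a strip that meets the spine exactly in its columns of tiles. For level $0$ the strip is a rectangle. The strip of a child lies in the strip of its parent. It runs through the layers of its box and makes its U-turns just to the left and right of the box, before the next column of the parent. We make the turns so narrow that the strips of different children are disjoint. Now we draw two kinds of disjoint loops.
\begin{itemize}
\item For each domino there are $M$ \emph{long loops}, numbered $1,\dots,M$. Each is a thin loop in the strip of the domino's level-$L$ ribbon. It crosses the spine twice in each of the $2M$ tiles of the domino and nowhere else. Different long loops in one strip run side by side.
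\item For each pair of vertically adjacent tiles there is a \emph{connector}. It is a tiny loop that crosses the spine once in each of the two tiles, next to their common boundary.
\end{itemize}
To ensure (L1), we replace the spine by a curve that runs along it three times at a tiny distance (forwards, backwards, forwards), and keep the cells on the middle run. We straighten this curve by a homeomorphism of the plane. Finally, we add a tiny keeper at the left end of every cell. This is our layout. Let $\cL$ be its set of loops.

A long loop has $24M$ edges, a connector has $12$, and a keeper has $4$. We give \emph{mass} $1$ to the edges of long loops and mass $M$ to all other edges. There are $KH$ tiles and at most $KH$ long loops. So $|\cL|\le3KH$, and the total mass $W$ is at most $40MKH$.

\subsubsection{The Equations}

\begin{thm}[\cite{Gri,Sch}]\label{thm:xor}
There is a constant $\gamma>0$ such that for every large $\nu$ there is a system $\Phi$ of $36\nu$ equations of the form $x_ix_jx_k=\pm1$ in variables $x_1,\dots,x_\nu\in\{\pm1\}$ with the following properties.
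\begin{itemize}
\item[(a)] No assignment satisfies more than $3/5$ of the equations, and no variable occurs in more than $\log\nu$ of them.
\item[(b)] There is a linear functional $\pE$ on the functions $\{\pm1\}^\nu\to\R$ with $\pE[1]=1$ and $\pE[g^2]\ge0$ for all $g$ of degree at most $\gamma\nu$. Its values on monomials lie in $[-1,1]$, and on the left-hand side of each equation its value is the right-hand side.
\end{itemize}
\end{thm}

A random system has these properties. Part (b) is the cited result, with $\pE$ set to $0$ on monomials of higher degree. Part (a) follows from Chernoff bounds and a union bound.

We take $\nu:=K/36$ and index the $K$ equations by the pairs $(b,\tau)\in[q]\times[M]$. We assign the variables to distinct columns of tiles within the block columns $p,\dots,q-p$. Every ribbon $R$ of level less than $L$ gets a private copy of $\Phi$, with its own variables. Each loop receives a \emph{list} of variables as follows.
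\begin{itemize}
\item Consider a tile of $R$ that lies in band $b$ and is the $\tau$-th tile of its block, in the direction of $R$. The list of its keeper contains the variable of $R$ assigned to its column, if there is one, and the three variables of equation $(b,\tau)$ of $R$.
\item The list of a connector consists of the variables common to the lists of its two keepers.
\item Consider a domino of $R$ in band $b$. The list of its $\tau$-th long loop contains the three variables of equation $(b,\tau)$ of $R$. We say that the loop is \emph{responsible} for this equation.
\end{itemize}
Every list has at most four variables from each copy of $\Phi$, and at most $4L$ variables in total. A \emph{symbol} of a loop $e$ is an assignment to its list. Let $\Sigma_e$ be the set of these symbols and $\Sigma:=\prod_{e\in\cL}\Sigma_e$.

Let $T$ be a family of tables $T_e:[N]\to\Sigma_e$. Consider an object of a loop $e$ with loop label $a$. It is \emph{valid} if $T_e(a)$ satisfies all equations for which $e$ is responsible and, in case the object is attached to a cell with keeper $e'$ and has cell label $a'$, the symbols $T_e(a)$ and $T_{e'}(a')$ agree on their common variables. The weight $w_T$ of a valid object is the mass of its edge divided by $W$. All other objects have weight $0$. For a labeling $a$, the weight of $I(a)$ depends only on $T(a)$. We define $f:\Sigma\to[0,1]$ by $f(T(a))=w_T(I(a))$.

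\begin{lem}\label{lem:sound}
For every family of tables $T$, every set of objects without conflicts has weight at most $s:=1-L/(2000K)$.
\end{lem}

\begin{proof}
We may assume that all objects in the set are valid. Let $V$ be the total mass of the edges that have no object in it. By (C1) the set has weight $1-V/W$, so it suffices to show that $V\ge LMH/48$. Suppose that $V$ is smaller.

An incomplete long loop contributes at least $1$ to $V$, and an incomplete connector or keeper contributes at least $M$. A cell is met by at most $2M$ long loops and two connectors. Hence at most $2V$ long loops and at most $2V/M<LH/24$ connectors are not intact. By Proposition~\ref{prop:labels}, every intact loop has a well-defined symbol. It agrees with the symbol of the keeper of each cell that the loop meets. Let $Z_\tau$ be the set of dominoes whose $\tau$-th long loop is not intact.

Fix a ribbon $R$ of level less than $L$. If all connectors within a column of tiles of $R$ are intact, then all keepers of this column give the same value to the variable assigned to it. Let $x$ be an assignment for the copy of $\Phi$ in $R$ that takes these values. Call equation $(b,\tau)$ \emph{damaged} if there is a non-intact connector within the column of one of its variables, or between two tiles of band $b$ that are the $\tau$-th tiles of their blocks. A connector damages at most $1+\log K$ equations. Since $K=qH^2$, at most $LH(1+\log K)/24\le K/15$ equations are damaged.

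We claim that $x$ satisfies equation $(b,\tau)$ if it is not damaged and band $b$ is not cut by $Z_\tau$. For each inner hop, choose a domino of band $b$ that spans it and whose $\tau$-th long loop is intact. The loops chosen for hops $i-1$ and $i$ both meet a $\tau$-th tile of block column $i$ in band $b$. The keepers and connectors between these two tiles all have the three variables of the equation in their lists. So all chosen loops give the same values to these variables, and these values satisfy the equation. The column of each of the three variables is met by one of the chosen loops, so the values are those of $x$. This proves the claim.

By Theorem~\ref{thm:xor}(a), band $b$ is cut by $Z_\tau$ for at least a fraction $2/5-1/15=1/3$ of the pairs $(b,\tau)$. This holds in every ribbon of level less than $L$. We apply Lemma~\ref{lem:cut} to each $Z_\tau$ and average over $\tau$. It follows that at least a fraction $L/(12q)$ of the long loops is not intact. There are at least $MqH/2$ long loops, so $2V\ge LMH/24$, a contradiction.
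\end{proof}

\subsection{Obtaining the Lower Bound}

Let $t\ge1$, and let $\cP$ be the set of segments from Lemma~\ref{lem:product} for our layout. Given families of tables $T=(T^1,\dots,T^t)$, we give the segment of a tuple $(o_1,\dots,o_t)$ the weight $w_T(o_1,\dots,o_t):=\prod_iw_{T^i}(o_i)$. For labelings $a=(a^1,\dots,a^t)$, the set $I(a):=I(a^1)\times\dots\times I(a^t)$ is independent. Its weight is $f_t(T(a))$, where $f_t(z^1,\dots,z^t):=\prod_if(z^i)$. We regard $f_t$ as a function of $m:=t|\cL|$ coordinates.

\begin{prop}\label{prop:opt}
For all $T$ we have $\OPT(w_T)\le s^t$.
\end{prop}

\begin{proof}
In an independent set, no two tuples conflict in the first position in which they differ. So the objects that occur as first entries have no conflicts, and their total weight is at most $s$ by Lemma~\ref{lem:sound}. The tuples with a given first entry have the same property in the remaining positions, and the claim follows by induction.
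\end{proof}

\begin{lem}\label{lem:density}
Let $d:=\lfloor\gamma K/144\rfloor$. There is a $d$-positive function $D:\Sigma^t\to\R$ with $|D|\le2^{4Lm}$ and $\E[D]=\E[Df_t]=1$.
\end{lem}

\begin{proof}
Take separate variables for each of the $t$ factors, so that there is one copy of $\Phi$ for each factor and each ribbon of level less than $L$. Let $\pE$ be the tensor product of the functionals of Theorem~\ref{thm:xor} over all copies. For an assignment $x$ to all variables, let $z(x)\in\Sigma^t$ consist of its restrictions to the lists. Define
\[
D(z):=|\Sigma^t|\cdot\pE\bigl[\mathbf 1_{z(x)=z}\bigr].
\]
Then $\E[Dg]=\pE[g(z(x))]$ for every function $g$. In particular $\E[D]=1$. The indicator is zero or a product of factors $(1\pm x_i)/2$, so $|D|\le|\Sigma^t|\le2^{4Lm}$.

If $g$ has degree at most $d$, then $g(z(x))$ has degree at most $4d\le\gamma\nu$ in the variables of each copy. A tensor product of positive semidefinite forms is positive semidefinite, so $\E[Dg^2]\ge0$.

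Finally, the symbols in $z(x)$ always agree on common variables. Hence $f_t(z(x))$ is a convex combination of indicators, each stating that certain equations hold, at most one from each copy. The functional $\pE$ has value $1$ on each of them.
\end{proof}

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that the following holds for all large $n$ and all $\rho$ with $1+(\log n)^{-c}\le\rho\le\log n$. There is a set of at most $n$ segments for which every relaxation and every dynamic program with ratio $\rho$ has size at least $n^{c\lambda(n)/\ln\rho}$. The same holds for triangles.
\end{thm}

\begin{proof}
Let $L$ be the largest integer for which $K=(36L^2)^{4L+1}$ is at most $(\log n)^{1/9}$. Then $L=\Theta(\lambda(n))$. Increasing $L$ by one multiplies $K$ by $L^{O(1)}$, so $K\ge(\log n)^{1/10}$. For $c\le1/20$ we therefore have $L/K\le\ln\rho\le10\ln K$. Set
\[
t:=\lceil 4000K\ln\rho/L\rceil,\qquad N:=\lfloor n^{1/(3t)}\rfloor .
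\]
Then $s^t\le\rho^{-2}$, $t=O(K\ln\rho/L)$, $t\le K^2$ and $m\le K^4$. Moreover $\log N\ge\log n/(4t)\ge K^7/4$. The layout has at most $W\le K^3\le N$ edges and hence at most $N^3$ objects. So $|\cP|\le N^{3t}\le n$.

Suppose that $\cP$ has a relaxation of size $r$ and ratio $\rho$. Let $F:=1/\rho-f_t$. By Proposition~\ref{prop:opt} we have $\rho\cdot\OPT(w_T)\le1/\rho$ for all $T$, and $F$ takes values in $[0,1]$. Lemma~\ref{lem:factor} gives positive semidefinite matrices of order $r+1$ with
\[
F(T(a))=1/\rho-w_T(I(a))=\Tr\bigl(X_{I(a)}Y_{w_T}\bigr)\qquad\text{for all $a$ and $T$.}
\]
The function $D$ from Lemma~\ref{lem:density} satisfies $|D|\le\Delta:=2^{K^5}$ and $\E[DF]=-\eps$, where $\eps:=1-1/\rho\ge1/K$. As $N\ge(8m\Delta/\eps)^{16}$, Lemma~\ref{lem:lifting} applies and yields
\[
r+1\ \ge\ N^{d/4}\ \ge\ n^{d/(16t)}\ =\ n^{\Omega(L/\ln\rho)} .
\]
For dynamic programs we use Lemma~\ref{lem:dp}.
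\end{proof}

Choosing $\ln\rho=c\lambda(n)/(2k)$ gives the following.

\begin{cor}
For every constant $k$, linear programs, semidefinite programs and dynamic programs of size $n^k$ for independent set of $n$ segments or triangles cannot achieve a ratio better than $(\log n)^{\Omega(1/(k\log\log\log n))}$. In particular, GEO-DP with a constant parameter has no constant approximation ratio, even for triangles.
\end{cor}

\begin{thebibliography}{99}

\bibitem{AHW} A.~Adamaszek, S.~Har-Peled, and A.~Wiese. Approximation schemes for independent set and sparse subsets of polygons. \emph{J. ACM}, 66(4):29, 2019.

\bibitem{AW13} A.~Adamaszek and A.~Wiese. Approximation schemes for maximum weight independent set of rectangles. In \emph{FOCS}, 2013.

\bibitem{AW14} A.~Adamaszek and A.~Wiese. A QPTAS for maximum weight independent set of polygons with polylogarithmically many vertices. In \emph{SODA}, 2014. arXiv:1307.4257.

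\bibitem{Bak} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM}, 41(1):153--180, 1994.

\bibitem{BFPS2} A.~Bazzi, S.~Fiorini, S.~Pokutta, and O.~Svensson. No small linear program approximates vertex cover within a factor $2-\eps$. In \emph{FOCS}, 2015.

\bibitem{BC} \'E.~Bonnet and Y.~Chang. QPTAS for Max Weight Independent Set in graphs with strongly edge-sublinear separators. arXiv:2610.16025, 2026.

\bibitem{BFPS} G.~Braun, S.~Fiorini, S.~Pokutta, and D.~Steurer. Approximation limits of linear programs (beyond hierarchies). In \emph{FOCS}, 2012.

\bibitem{CKO} M.~C\'aceres, S.~Kisfaludi-Bak, and S.~Odak. Shifting is optimal under Gap-ETH: a lower bound framework for geometric approximation schemes. arXiv:2607.06069, 2026.

\bibitem{CW} P.~Chalermsook and B.~Walczak. Coloring and maximum weight independent set of rectangles. In \emph{SODA}, 2021.

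\bibitem{CLRS} S.~O. Chan, J.~R. Lee, P.~Raghavendra, and D.~Steurer. Approximate constraint satisfaction requires large LP relaxations. In \emph{FOCS}, 2013.

\bibitem{CE} J.~Chuzhoy and A.~Ene. On approximating maximum independent set of rectangles. In \emph{FOCS}, 2016.

\bibitem{CPW} J.~Cslovjecsek, M.~Pilipczuk, and K.~W\k{e}grzycki. A polynomial-time $\mathrm{OPT}^\eps$-approximation algorithm for maximum independent set of connected subgraphs in a planar graph. In \emph{SODA}, 2024.

\bibitem{FP} J.~Fox and J.~Pach. Computing the independence number of intersection graphs. In \emph{SODA}, 2011.

\bibitem{GRR} R.~Gajjala, R.~Raman, and S.~Ray. Guillotine cuts for rectangle packings and independent sets. arXiv:2612.06102, 2026.

\bibitem{GKMMPW} W.~G\'alvez, A.~Khan, M.~Mari, T.~M\"omke, M.~R. Pittu, and A.~Wiese. A 3-approximation algorithm for maximum independent set of rectangles. In \emph{SODA}, 2022.

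\bibitem{GJ} M.~R. Garey and D.~S. Johnson. \emph{Computers and Intractability}. W.~H. Freeman, 1979.

\bibitem{GPT} J.~Gouveia, P.~A. Parrilo, and R.~R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.}, 38(2):248--264, 2013.

\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 259:613--622, 2001.

\bibitem{JS} S.~Jukna and H.~Seiwert. Approximation limitations of pure dynamic programming. \emph{SIAM J. Comput.}, 49(1), 2020.

\bibitem{Kor} T.~Korhonen. Lower bounds on dynamic programming for maximum weight independent set. In \emph{ICALP}, 2021.

\bibitem{KN} J.~Kratochv\'il and J.~Ne\v{s}et\v{r}il. Independent set and clique problems in intersection-defined classes of graphs. \emph{Comment. Math. Univ. Carolin.}, 31(1):85--93, 1990.

\bibitem{LRS} J.~R. Lee, P.~Raghavendra, and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. In \emph{STOC}, 2015.

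\bibitem{MRC} R.~K. Martin, R.~L. Rardin, and B.~A. Campbell. Polyhedral characterization of discrete dynamic programming. \emph{Oper. Res.}, 38(1):127--138, 1990.

\bibitem{Marx} D.~Marx. On the optimality of planar and geometric approximation schemes. In \emph{FOCS}, 2007.

\bibitem{Mit} J.~S.~B. Mitchell. Approximating maximum independent set for rectangles in the plane. In \emph{FOCS}, 2021.

\bibitem{PT} J.~Pach and G.~Tardos. Cutting glass. \emph{Discrete Comput. Geom.}, 24:481--496, 2000.

\bibitem{PLW} M.~Pilipczuk, E.~J. van Leeuwen, and A.~Wiese. Quasi-polynomial time approximation schemes for packing and covering problems in planar graphs. \emph{Algorithmica}, 82, 2020.

\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem{Yan} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.}, 43(3):441--466, 1991.

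\bibitem{Zuc} D.~Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. \emph{Theory Comput.}, 3:103--128, 2007.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:lifting}}\label{apx:lifting}

We follow the three steps of~\cite{LRS}. We normalize the factorization, replace the matrices $Y_T$ by squares of polynomials in the table entries, and use that a random $a$ sees only a low degree.

Let $u:=\eps/(8\Delta)$. Then $u\le1/8$ and $N\ge(m/u)^{16}$. Also $d<m$, since otherwise $F$ would be the square of a function of degree at most $d$. Assume for a contradiction that $r<N^{d/4}$. We choose $a$ and all table entries uniformly and independently. Then $T(a)$ is uniform for every fixed $a$.

\paragraph{Normalization.}
Let $S:=\E_aX_a$. The range of each $X_a$ lies in the range of $S$, so we may restrict all matrices to that range and assume that $S$ is invertible. This does not increase $r$. Replace $X_a$ by $S^{-1/2}X_aS^{-1/2}$ and $Y_T$ by $S^{1/2}Y_TS^{1/2}$. Now $\E_aX_a=\Id$ and $\Tr Y_T=\E_aF(T(a))\le1$.

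Let $X'_a:=X_a$ if $\Tr X_a\le r/(4u)$, and $X'_a:=0$ otherwise. By Markov's inequality the second case has probability at most $4u$. Define
\[
A_T:=\frac1\Delta\,\E_a\bigl[D(T(a))\,X'_a\bigr].
\]
The eigenvalues of $A_T$ lie in $[-1,1]$, and
\[
\E_T\Tr(A_TY_T)\ \le\ \frac{\E[DF]}{\Delta}+4u\ \le\ -4u .
\]
Since $Y_T\succeq0$ and $\Tr Y_T\le1$, it follows that with probability at least $2u$ the matrix $A_T$ has an eigenvalue that is at most $-2u$.

\paragraph{A polynomial in the table entries.}
Let $k:=\lceil u^{-1}\ln(r/u^2)\rceil$ and $B_T:=(\Id-A_T)^k$. For a matrix-valued function $G$ of $T$ write $\|G\|^2:=\E_T\|G_T\|_F^2$, where $\|\cdot\|_F$ is the Frobenius norm. Note that $\|B\|>0$. An eigenvalue $\sigma$ of $A_T$ contributes $(\sigma+u/2)(1-\sigma)^{2k}$ to $\Tr((A_T+\frac u2\Id)B_T^2)$. This contribution is at most $2(1+u/2)^{2k}$ for every $\sigma$, at most $0$ if $\sigma\le-u/2$, and at most $-u(1+2u)^{2k}$ if $\sigma\le-2u$. Therefore
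\[
\E_T\Tr\bigl((A_T+\tfrac u2\Id)B_T^2\bigr)\ \le\ 2r(1+u/2)^{2k}-2u^2(1+2u)^{2k}\ \le\ 0,
\]
where we used $\frac{1+2u}{1+u/2}\ge1+u$ and $(1+u)^{2k}\ge e^{uk}\ge r/u^2$. In other words,
\begin{equation}\label{eq:neg}
\E_T\Tr(A_TB_T^2)\ \le\ -\frac u2\,\|B\|^2 .
\end{equation}
From $r<N^{d/4}$ and $d<m$ we get $k\le u^{-1}m\ln N$. Hence $mk\le N^{1/8}\ln N\le N^{1/2}$.

\paragraph{Reducing the degree.}
The matrix $A_T$ is a sum of terms that depend on one entry of each table. So $B_T$ is a sum of terms that depend on at most $k$ entries of each table. Consider the Efron--Stein decomposition $B=\sum_UB^{U}$, where $U$ ranges over sets of table entries, $B^U$ depends only on the entries in $U$, and the $B^U$ are pairwise orthogonal with respect to $\|\cdot\|$. Only sets $U$ with at most $k$ entries of each table occur.

For $a\in[N]^m$, let $B^a$ be the sum of those $B^U$ for which $U$ contains more than $d$ of the $m$ entries selected by $a$. For a fixed $U$ and a random $a$ this has probability at most $\binom{m}{d+1}(k/N)^{d+1}\le N^{-(d+1)/2}$. By orthogonality,
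\begin{equation}\label{eq:high}
\E_a\|B^a\|\ \le\ \bigl(\E_a\|B^a\|^2\bigr)^{1/2}\ \le\ N^{-(d+1)/4}\,\|B\| .
\end{equation}
Fix $a$ and let $Q:=(X'_a)^{1/2}$. If we also fix the table entries that $a$ does not select, then every entry of the matrix $Q(B_T-B^a_T)$ is a function of $T(a)$ of degree at most $d$. As $D$ is $d$-positive,
\[
\E_T\bigl[D(T(a))\,\|Q(B_T-B^a_T)\|_F^2\bigr]\ \ge\ 0 .
\]
Moreover, $\Tr(X'_aB_T^2)=\|QB_T\|_F^2$, and
\[
\Bigl|\,\|QB_T\|_F^2-\|Q(B_T-B^a_T)\|_F^2\Bigr|\ \le\ \frac{r}{4u}\,\|B^a_T\|_F\,\|2B_T-B^a_T\|_F .
\]
Orthogonality gives $\|2B-B^a\|\le2\|B\|$. By the Cauchy--Schwarz inequality and~\eqref{eq:high},
\[
\E_T\Tr(A_TB_T^2)\ =\ \frac1\Delta\,\E_a\E_T\bigl[D(T(a))\Tr(X'_aB_T^2)\bigr]\ \ge\ -\frac{r}{2u}\,N^{-(d+1)/4}\,\|B\|^2 .
\]
Comparing with~\eqref{eq:neg} yields $r\ge u^2N^{(d+1)/4}\ge N^{d/4}$, a contradiction. \qed

\section{Other Omitted Proofs}\label{apx:other}

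\begin{proof}[Proof of Lemma~\ref{lem:dp}]
Each sum or maximum gate has two \emph{wires}, which lead to its inputs. Introduce a nonnegative variable for each wire. For a gate $g$, let $y_g$ be the sum of the variables on the wires that lead to $g$, plus $1$ if $g$ is the last gate. We require that both wires of a sum gate $g$ have value $y_g$, and that the two wires of a maximum gate $g$ have total value $y_g$. For $P\in\cP$, let $y_P$ be the sum of $y_g$ over the gates that are equal to $w(P)$.

Fix $w\ge0$ and let $v(g)$ be the value of gate $g$. For each sum or maximum gate $g$, the product $y_gv(g)$ is at least the sum, over its two wires, of the variable of the wire times the value of the input. Adding these inequalities gives $\sum_Pw(P)y_P\le\DP(w)$. Equality holds if every maximum gate uses only a wire to a larger input.

Let $\cX$ be the set of all $x$ with $0\le x_P\le\rho y_P$ for all $P\in\cP$ and some feasible $y$. For $w\ge0$, the maximum of $w\cdot x$ over $\cX$ is $\rho\cdot\DP(w)$, which lies between $\OPT(w)$ and $\rho\cdot\OPT(w)$. The polytope $\cX$ is downward closed in $\R^{\cP}_{\ge0}$, so any nonnegative vector outside it is separated from it by some $w\ge0$. Hence $\cX$ contains the characteristic vector of every independent set. It is described by at most $2r+2|\cP|$ nonnegative variables, including slack variables. Finally, $|\cP|\le r$ because every weight must occur as a gate.
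\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Restrict all matrices to the subspace spanned by the ranges of the feasible matrices. This does not change $\cX$, and afterwards some feasible matrix is positive definite. Let $w\ge0$ satisfy $\rho\cdot\OPT(w)\le C$, so that $w\cdot\pi(X)\le C$ for all feasible $X$. By strong duality for semidefinite programs, there are a matrix $Y\succeq0$ and a number $\kappa\ge0$ with $C-w\cdot\pi(X)=\Tr(XY)+\kappa$ for all feasible $X$. We obtain $Y_w$ from $Y$ by appending the diagonal entry $\kappa$. We obtain $X_I$ from a feasible matrix that $\pi$ maps to the characteristic vector of $I$ by appending the diagonal entry $1$. If necessary, we pad both with zeros to order $r+1$.
\end{proof}

\end{document}
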